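\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\BMO}{{\rm BMO}}
\newcommand{\LMO}{L^{\alpha}\mathit{mo}}
\newcommand{\LMOI}{\mathit{Lmo}}
\DeclareMathOperator{\osc}{Osc}
\DeclareMathOperator{\av}{Avg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Non-uniqueness from BMO vorticity]{Yudovich's theorem fails for initial vorticity in BMO: the sharp threshold along the $(\LMO)_\alpha$ scale}
\author{Claude}
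\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yudovich's theorem gives uniqueness for the 2D Euler equations when the initial vorticity is bounded and the curl of the force is in $L^1_tL^\infty_x$. We prove that the first assumption cannot be relaxed to $\BMO$. We construct a compactly supported vorticity which belongs to $\LMO$ for every $\alpha<1$, and an arbitrarily small force with curl in $L^1_tC^0_x$, for which there are two solutions. It follows that, for this class of forces, uniqueness and the uniform inviscid limit hold for data in $\LMO$ if and only if $\alpha\geq1$.
\end{abstract}

\maketitle

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

This paper determines how far the theory of planar ideal flows extends from bounded initial vorticities towards $\BMO$. The distance between these two classes is measured by the spaces $\LMO$, in which the mean oscillation on a ball of small radius $r$ is $O(|\ln r|^{-\alpha})$. The value $\alpha=0$ corresponds to $\BMO$, and the elements of $\LMO$ are bounded when $\alpha>1$.

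We write the Euler equations in terms of the vorticity,
\begin{equation}\label{E}
(E)\qquad \partial_t\omega+u\cdot\nabla\omega=g,\qquad u=K*\omega,\qquad \omega_{|t=0}=\omega_0,
\end{equation}
where $K(x)=x^\perp/(2\pi|x|^2)$ and $g$ is the curl of the external force. The Navier--Stokes equations with viscosity $\varepsilon>0$ are
\begin{equation}\label{NS}
(NS_\varepsilon)\qquad \partial_t\omega^\varepsilon+u^\varepsilon\cdot\nabla\omega^\varepsilon-\varepsilon\Delta\omega^\varepsilon=g,\qquad u^\varepsilon=K*\omega^\varepsilon,\qquad \omega^\varepsilon_{|t=0}=\omega_0.
\end{equation}
By a \emph{solution} of $(E)$ we mean a compactly supported distributional solution which belongs to $L^\infty([0,T],L^p)$ for all $p<\infty$. By \cite{DL}, such a solution is renormalized and continuous in time with values in $L^p$.

Yudovich \cite{Y1} proved existence and uniqueness for $\omega_0\in L^\infty$ and $g\in L^1_tL^\infty_x$. He later allowed $\|\omega_0\|_{L^p}$ to grow slowly with $p$, for instance like $\ln p$ \cite{Y2}. The corresponding inviscid limits are due to Chemin \cite{Ch} and Kelliher \cite{Ke}. Vishik \cite{V1} showed that there is at most one solution which \emph{remains} in $\BMO$ (see also \cite{MR}). This suggests that $\BMO$ might be the natural space of data, and several works have moved towards it. Bernicot and Keraani \cite{BK2} and Bernicot and Hmidi \cite{BH} proved global well-posedness in subspaces of $\BMO$ containing unbounded functions, under an additional condition on the averages over nested balls; see also \cite{CMZ}. Bernicot, Elgindi and Keraani \cite{BEK} obtained quantitative inviscid limits in the space of \cite{BK2} and in $\LMO$ for $\alpha=1$. For general data in $\LMO$ with $0\leq\alpha<1$, neither uniqueness nor the inviscid limit was known. Shikh Khalil \cite{SK} recently proved norm inflation in $\BMO$, for solutions which are still unique.

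On the negative side, Vishik \cite{V2,ABC} proved non-uniqueness in $L^p$, $2<p<\infty$, with a force $g$ which is in $L^1_tL^p_x$ but not in Yudovich's class. Unforced examples in $\bigcap_{p<\infty}L^p$ have recently been given by Choi \cite{Choi}, Coiculescu \cite{Co} and Hou, Qin, Song and Zhang \cite{HQSZ}. The last work reaches every bound $\|\omega_0\|_{L^p}\lesssim\Theta(p)$ with $\int^\infty dp/\Theta(p)<\infty$, and shows that its arrays of vortices evolve uniquely when this integral diverges. Since a compactly supported $\BMO$ function satisfies $\|\omega_0\|_{L^p}\lesssim p$, the space $\BMO$ lies on the uniqueness side of that dichotomy.

Our main result is the following (the notation is recalled in Section \ref{sec:def}).

\begin{theorem}\label{main}
Let $T>0$. There exist a vorticity $\omega_0$ and a force $g\in L^1([0,T],C^0(\R^2))$, both of zero mean, supported in the unit ball and smooth in $x$ away from the origin, such that
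\begin{equation}\label{modulus}
\osc(\omega_0,r)\leq C\,\frac{(\ln|\ln r|)^{29}}{|\ln r|},\qquad 0<r\leq\tfrac1{10},
\end{equation}
and such that $(E)$ has two distinct solutions on $[0,T]$. In particular $\omega_0\in\BMO$, and $\omega_0\in\LMO$ for every $\alpha<1$. Given $\alpha<1$, the quantity $\|\omega_0\|_{\LMO}+\|g\|_{L^1L^\infty}$ can be made arbitrarily small.
\end{theorem}

\begin{remark}
The force belongs to Yudovich's class. With the same $g$, every compactly supported datum in $L^\infty$ or in $\LMOI$ has exactly one solution. The two solutions of the theorem have finite energy and satisfy $\|\omega(t)\|_{L^p}\lesssim(\ln p)^{16}$ for $p\geq2$.
\end{remark}

\begin{remark}
By \cite{BH,BEK}, the initial velocity has modulus of continuity $r|\ln r|^\beta$ for every $\beta>0$. It is thus more regular than the velocity of a general bounded vorticity. The flow has to lose this regularity before it can lose uniqueness.
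\end{remark}

Our second result locates the threshold on the scale. Fix $T>0$. Let $\mathcal B_\alpha$ be the set of pairs $(\omega_0,g)$ which are smooth in $x$, of zero mean, supported in the unit ball, and satisfy $\|\omega_0\|_{\LMO}+\|g\|_{L^1L^\infty}\leq1$.

\begin{theorem}\label{threshold}
For $\alpha\geq0$ the following are equivalent:
\begin{itemize}
\item[a)] $\alpha\geq1$;
\item[b)] for all compactly supported $\omega_0\in\LMO$ and $g\in L^1([0,T],L^\infty)$, the solution of $(E)$ is unique;
\item[c)] $\displaystyle\liminf_{\varepsilon\to0}\ \sup_{\mathcal B_\alpha}\|u^\varepsilon-u\|_{L^\infty([0,T],L^2)}=0$.
\end{itemize}
When they hold, the lower limit in {\rm c)} is a limit.
\end{theorem}

\begin{remark}
That a) implies b) and c) is essentially contained in \cite{Y2,Ke,BEK}. The converse implications are new. They show that for $\alpha<1$ no rate of convergence, however slow, can be given in terms of the norms of the data.
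\end{remark}

\begin{remark}
The force is used in an essential way, and we do not settle the case $g=0$. Nor do we decide whether $u^\varepsilon$ converges for the fixed pair of Theorem \ref{main}.
\end{remark}

The proof rests on three ideas. The first is a way to produce a large strain from a small oscillation. A cross $A\sgn(x_1x_2)$ which extends over $m$ scales creates a strain of order $Am$, as observed by Bahouri and Chemin \cite{BC}, but its $\BMO$ norm is of order $A$. By contrast, a very flat row of stripes of amplitude $\pm A$ with logarithmic edges can have norm $A/m$. We stretch such a row vertically, which undoes the smallness of the norm, as the logarithmic composition estimate of \cite{BK} permits. We then slide its lower half by one stripe and flatten it again. The result is a row of crosses, and the three operations require only a small force in $L^1_tL^\infty_x$.

The second idea is to use this strain as an amplifier. A perturbation is recorded on a short wave, the wave is stretched, and a second wave converts it to a low frequency. This is the Orr mechanism followed by an echo, a combination familiar from the study of shear flows \cite{Orr,BM}.

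The third idea is that the second solution never has to be described. We only prove that if it differs from the first one by a certain amount in one amplifier, then for a suitable force it soon differs by a larger amount in the next one. Any uncontrolled growth of the difference works in our favour. We start from a seed at depth $N$ and let $N\to\infty$. Such cascades from small to large scales go back to Lorenz \cite{Lo}, and this way of passing to the limit is also used in \cite{Choi,HQSZ}. The use of a force to absorb the errors of a multiscale construction is in the spirit of \cite{CM}.

Section \ref{sec:def} contains the definitions and some estimates on the Biot--Savart law. The building block is constructed in Section \ref{sec:block}. Sections \ref{sec:transfer} and \ref{sec:ampli} deal with the transmission and the amplification of a perturbation. Both theorems are proved in Section \ref{sec:proof}.

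\section{Definitions and preliminary estimates}\label{sec:def}

We write $\nabla^\perp=(-\partial_2,\partial_1)$ and denote the Leray projector by $\PP$. We fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and we use the same letter for its restriction to a line through the origin.

\subsection{The spaces $\LMO$}

\begin{definition}
For $f\in L^1_{\rm loc}(\R^2)$, let $\osc(f,r)$ be the supremum of $\av_B|f-\av_Bf|$ over the balls $B$ of radius $r$. We set $\|f\|_{\BMO}=\sup_{r>0}\osc(f,r)$ and
$$\|f\|_{\LMO}=\sup_{0<r\leq1/2}|\ln r|^\alpha\osc(f,r)+\sup_{|B|=1}\int_B|f|.$$
For $\alpha=1$ the space is denoted by $\LMOI$.
\end{definition}

\begin{remark}\label{rem:bmo}
We will use the following standard facts.
\begin{itemize}
\item[a)] $\osc(f,r)\leq C\osc(f,r')$ if $r\leq r'\leq2r$.
\item[b)] $\|F(f_1,f_2)\|_{\BMO}\leq C\|\nabla F\|_{L^\infty}(\|f_1\|_{\BMO}+\|f_2\|_{\BMO})$.
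\item[c)] The functions $\ln|\sin x_1|$ and $\ln|x_2-\gamma(x_1)|$, where $|\gamma'|\leq1$, are bounded in $\BMO$ by an absolute constant.
\end{itemize}
\end{remark}

\begin{lemma}\label{lem:Lp}
If $f\in\LMOI$ is supported in $B(0,R)$, then $\|f\|_{L^p}\leq C_R\|f\|_{\LMOI}\ln p$ for $p\geq2$.
\end{lemma}

\begin{proof}
Assume that $\|f\|_{\LMOI}=1$ and that $p$ is an integer. Let $Q$ be a dyadic square of side $2^{-p}$. A telescopic sum gives $|\av_Qf|\leq C\ln p$. The $\BMO$ norm of $f$ on $Q$ is at most $C/p$, so $\av_Q|f-\av_Qf|^p\leq C^p$ by the John--Nirenberg inequality. It remains to sum over $Q$.
\end{proof}

\subsection{The velocity of stripes and of crosses}

Let $\omega$ be bounded, $2\pi$-periodic and of zero mean in $x_1$, and zero for large $|x_2|$. The decaying periodic solution of $\Delta\psi=\omega$ is the convolution over one period $\psi=G*\omega$, where
$$G(x)=\frac1{4\pi}\ln\Big(1-\frac{\cos x_1}{\cosh x_2}\Big).$$
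Indeed, $G$ differs from the Green function of the cylinder by a function of $x_2$. The kernel $G$ and its derivatives decay like $e^{-|x_2|}$, and $G-\frac1{2\pi}\ln|x|$ is smooth near the origin. In particular $|\psi|+|\nabla\psi|\leq C\|\omega\|_{L^\infty}$. The second part of the next lemma is a variant of the key lemma of Kiselev and \v Sver\'ak \cite{KS}.

\begin{lemma}\label{lem:cross}
Let $f$ be smooth, zero for large $|x_2|$, and even with respect to each line $x_1\in\pi\mathbb Z$. Assume that $|f|\leq1$, and set $D=1+\int_0^1\osc(f,r)\frac{dr}r$. Write $u=\nabla^\perp G*\omega$.
\begin{itemize}
\item[a)] If $\omega=\sgn(\sin x_1)f$, then $\|\nabla u\|_{L^\infty}\leq CD$ and $|u_1|\leq CD|\sin x_1|$.
\item[b)] If $f$ is also even in $x_2$ and $\omega=\sgn(x_2\sin x_1)f$, then for $|x_1|\leq\pi/2$
\begin{equation}\label{strain}
\nabla u(x)=\Sigma(|x|)\begin{pmatrix}1&0\\0&-1\end{pmatrix}+O(D),\qquad \Sigma(d)=\frac1\pi\int_{d<|z|<1}\frac{|z_1z_2|}{|z|^4}f(z)\,dz.
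\end{equation}
Moreover, on the whole plane,
\begin{equation}\label{flux}
\big|u\cdot\nabla\ln|x_2\sin x_1|\big|\leq CD.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Up to $O(1)$, the matrix $\nabla^2\psi(x)$ is the principal value of $\int_{|z-x|<1}\mathcal K(x-z)\omega(z)\,dz$, where $\mathcal K=\frac1{2\pi}\nabla^2\ln|\cdot|$.

a) On each annulus $2^{-j-1}<|z-x|<2^{-j}$, replace $f$ by its average over $B(x,2^{-j})$. The total error is $O(D)$. The ball $B(x,1)$ meets at most one line of discontinuity of the sign, say at distance $d$ from $x$. The kernel $\mathcal K$ has zero integral on every half-circle. So the integral of $\mathcal K(x-z)\sgn(\sin z_1)$ over the circle $|z-x|=r$ vanishes for $r<d$ and is $O(d/r^2)$ for $r>d$. Integrating in $r$ gives the first bound. The second follows since $u_1=0$ on the lines $x_1\in\pi\mathbb Z$.

b) The ball of centre $x$ and radius $\min(|x|/2,1)$ meets at most one line of discontinuity, so it contributes $O(D)$ as before. The remaining integral is $\int_{|x|<|z|<1}\mathcal K(z)\omega(z)\,dz+O(1)$, and its diagonal entries vanish by symmetry. This gives \eqref{strain}.

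By translation it suffices to prove \eqref{flux} for $|x_1|\leq\pi/2$. We have $|\Sigma(d)-\Sigma(d')|\leq C|\ln(d/d')|$, and $u_i=0$ when $x_i=0$. Therefore
$$\frac{u_1(x)}{x_1}=\int_0^1\partial_1u_1(sx_1,x_2)\,ds=\Sigma(|x|)+O(D),\qquad \frac{u_2(x)}{x_2}=-\Sigma(|x|)+O(D).$$
Since $(x_1\cot x_1-1)\Sigma(|x|)$ is bounded, $u_1\cot x_1+u_2/x_2=O(D)$.
\end{proof}

\subsection{An energy inequality}

\begin{lemma}\label{lem:energy}
Let $\zeta,\mu,F$ be smooth and compactly supported in $x$, with $\int\zeta=0$, and let $v=K*\zeta$. Assume that
$$\partial_t\zeta+b\cdot\nabla\zeta+v\cdot\nabla\mu=\dv F,$$
where $b$ is Lipschitz and divergence free. Then, with the operator norm on matrices,
$$\frac d{dt}\|v\|_{L^2}\leq\|\nabla b\|_{L^\infty}\|v\|_{L^2}+\|F\|_{L^2}.$$
\end{lemma}

\begin{proof}
Write $v=\nabla^\perp\psi$ and multiply the equation by $-\psi$. The term in $\mu$ disappears because $v\cdot\nabla\psi=0$. We get $\frac12\frac d{dt}\|v\|_{L^2}^2=\int\nabla\psi\cdot(\nabla b)\nabla\psi+\int F\cdot\nabla\psi$.
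\end{proof}

\section{A large strain from a small oscillation}\label{sec:block}

For a large integer $n$ we set
\begin{equation}\label{param}
\begin{gathered}
\tau=n^{-3},\qquad A=n^8,\qquad m=e^{\sqrt n},\qquad P=n^6m,\\
\ell=e^{-100P},\qquad r=\ell^{100},\qquad k=r^{-7},\qquad\delta=k^{-100}.
\end{gathered}
\end{equation}
We add the index $n$ when needed. The constants $C,c$ do not depend on $n$, and $o(\cdot)$ refers to $n\to\infty$. Note that $m/\tau=\tau P$, $Am=n^2P$ and $Am\tau=P/n$. For a compactly supported divergence-free field $U$ with vorticity $\Omega$, we write
$$\E(U)=\partial_t\Omega+U\cdot\nabla\Omega$$
for the force which makes it a solution.

\begin{proposition}\label{prop:block}
For large $n$ there is a divergence-free field on $[0,2]\times\R^2$, called the \emph{dormant block}. For each $t_0\in[1,3/2]$ there is a second one, called the \emph{block fired at $t_0$}, which agrees with the first up to time $t_0$. These fields $U$ are supported in $B(0,e^{-P}/2)$ and are Lipschitz in time with values in every $C^j$. On $[1,2]\times\R^2$ they are bounded in every $C^j$, uniformly in $t_0$. They have the following properties.
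\begin{itemize}
\item[(i)] $|U|\leq1$, $|\Omega|\leq2A$, $|\nabla\Omega|\leq e^{7P}$, and
$$\|\Omega(0)\|_{\BMO}\leq CA/m,\qquad\|\E(U)\|_{L^1L^\infty}\leq Cn^{-3}.$$
\item[(ii)] For $t\geq1$ and $|x|\leq\ell$,
$$U=\big(x_1(b_1-\Lambda),\,x_2(b_2+\Lambda)\big),$$
where $\Lambda=\Lambda(t)$, $|\Lambda|\leq P^2$, $b_i(t,0)=0$ and $|\nabla^jb_i|\leq\ell^{-j}$ for $j\leq20$.
\item[(iii)] For $t\in[1,2]$ there are open sets $B(0,e^{-7P})\subset G_t\subset B(0,e^{-4P})$, depending continuously on $t$, such that $\Omega(t)=0$ near $\overline{G_t}$. Every point of $\partial G_t$ is within $\ell^{1/2}$ of a point $x'$ such that $B(x',\ell)\subset G_s$ whenever $|s-t|\leq\ell$. As long as a smooth field $w$ satisfies $|w|\leq e^{-8P}$ on $\partial G_t$, no trajectory of $U+w$ enters $G_t$.
\item[(iv)] For the block fired at $t_0$, let $\lambda(t)=\exp\int_{t_0}^t\Lambda$. There are times $t_0<t_1<t_2\leq t_0+Cn^{-2}$ such that
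$$\lambda(t_1)=k,\qquad\lambda(t_2)=1,\qquad\int_{t_i}^{t_{i+1}}|\Lambda|\leq\ln k+P\quad(i=0,1).$$
\end{itemize}
\end{proposition}

The block is the sum of an outer field, which imposes a uniform strain near the origin, and of a pattern of amplitude $A$ deformed by this strain.

\subsection{The outer field}

\begin{lemma}\label{lem:outer}
There is a smooth divergence-free field $Y$, supported in $B(0,2e^{-3P/2})$ and equal to $(x_1,-x_2)$ on $B(0,e^{-4P})$, such that
$$|\nabla Y|\leq C,\quad|\curl Y|\leq C/P,\quad|\nabla\curl Y|\leq e^{4P},\quad|Y\cdot\nabla\curl Y|\leq C/P^2.$$
\end{lemma}

\begin{proof}
Fix a nonzero function $0\leq q_0\in C_c^\infty(-3,-2)$. Let
$$\Gamma(x)=\sgn(x_1x_2)\,q_0\Big(\frac{\ln|x_1|}P\Big)\,q_0\Big(\frac{\ln|x_2|}P\Big),$$
let $\psi$ be its Newtonian potential, and let $u=\nabla^\perp\psi$. The usual logarithmic estimate gives $|\nabla u|\leq CP$, so $|u_i|\leq CP|x_i|$ by symmetry. Since $|x_i\partial_i\Gamma|\leq C/P$, we get $|u\cdot\nabla\Gamma|\leq C$. The number $\Lambda_0=\partial_1u_1(0)=\frac1\pi\int z_1z_2|z|^{-4}\Gamma\,dz$ is comparable to $P$.

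The function $\psi$ is odd in each variable, and harmonic for $|x|<e^{-3P}$ and for $|x|>2e^{-2P}$. Hence, for $j\leq3$, the bound $Ce^{-2P}|x|^{2-j}$ holds for $|\nabla^j\psi|$ where $|x|\simeq e^{-3P/2}$, and for $|\nabla^j(\psi+\Lambda_0x_1x_2)|$ where $|x|\simeq e^{-4P}$. Therefore
$$Y=\Lambda_0^{-1}\nabla^\perp\big[\chi(e^{3P/2}x)\psi-\chi(e^{4P}x)(\psi+\Lambda_0x_1x_2)\big]$$
has the required properties.
\end{proof}

We will choose a smooth function $\sigma:[0,2]\to[-m,5m]$ with $\dot\sigma(0)=0$ and $\int|\ddot\sigma|\leq Cm/\tau$. The lemma then gives
\begin{equation}\label{outerforce}
\|\E(\dot\sigma Y)\|_{L^1L^\infty}\leq C\tau.
\end{equation}
Set $L=e^{-6P}$ and $W=e^P$, and introduce the coordinates $y$ by
$$x_1=Le^{\sigma}y_1,\qquad x_2=Le^{-\sigma}y_2.$$
The block will be
$$U=\dot\sigma Y+L^2\nabla_x^\perp\Psi,$$
where $\Psi(t,y)$ is supported in $|y|\leq8W$. This region lies in $B(0,e^{-4P})$, where the trajectories of $\dot\sigma Y$ are given by $y={\rm const}$. In that ball we thus have
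\begin{equation}\label{iny}
\Omega=\Delta_\sigma\Psi:=(e^{-2\sigma}\partial_{y_1}^2+e^{2\sigma}\partial_{y_2}^2)\Psi,\qquad \E(U)=(\partial_t+\nabla_y^\perp\Psi\cdot\nabla_y)\Omega,
\end{equation}
the time derivative being taken at fixed $y$.

\subsection{The periodic pattern}

Fix $q\in C_c^\infty(0,2)$ with $|q|\leq1$ and $\int_0^1q<0<\int_0^2q$. Fix a smooth function $0\leq q_1\leq1$, equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,\infty)$. Define
$$F(y)=q\Big(\frac{\ln|y_2\sin y_1|}m\Big)\,q_1\Big(\frac{\ln|y_2|}m\Big).$$
This function is smooth, $\|F\|_{C^2}\leq e^{Cm}$, and its total variation on each vertical line is at most $C$. On its support,
\begin{equation}\label{suppF}
|y_2\sin y_1|\geq1,\qquad1\leq|y_2|\leq e^{4m},\qquad|\sin y_1|\geq e^{-4m}.
\end{equation}

We apply Lemma \ref{lem:cross} in the variables $X=(y_1,e^{-2\sigma}y_2)$, which are a dilate of $x$. Given a periodic vorticity $S$, let $\mathsf u=\nabla^\perp G*S$ be its velocity in these variables. Then
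$$v:=\nabla_y^\perp\Delta_\sigma^{-1}S=(\mathsf u_1,e^{2\sigma}\mathsf u_2).$$
Suppose that $e^{-2\sigma}|\gamma'|\leq1$, and view $f=F(y_1,y_2-\gamma(y_1))$ as a function of $X$. By Remark \ref{rem:bmo},
\begin{equation}\label{dini}
\osc(f,\rho)\leq C\min(1/m,e^{Cm}\rho),\qquad\text{hence}\qquad D\leq C.
\end{equation}

We now describe the pattern in three phases. With a view to the localization, we allow any amplitude $aA$ with $a\in[0,1]$.

\medskip
\emph{First phase: stretching, $0\leq t\leq\tau$.} The function $\sigma$ decreases from $5m$ to $-m$. It is constant near both endpoints and satisfies $\dot\sigma\leq-m$ on $[1/m,\tau-1/m]$. The vorticity is
$$S^a(t,y)=aA\sgn(\sin y_1)\,F\big(y_1,y_2-\gamma^a(t,y_1)\big).$$
It has a thin empty slit along the graph of $\gamma=\gamma^a$. We require this slit to move with the fluid and to be straight at the end of the phase:
\begin{equation}\label{curve}
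\partial_t\gamma+v_1(t,y_1,\gamma)\,\partial_1\gamma=v_2(t,y_1,\gamma),\qquad\gamma(\tau,\cdot)=0.
\end{equation}

\begin{lemma}\label{lem:curve}
Problem \eqref{curve} has a smooth solution on $[0,\tau]$ which is even with respect to each point of $\pi\mathbb Z$ and satisfies $e^{-2\sigma}|\partial_1\gamma|\leq1$. Moreover
\begin{gather}
|\partial_tS^a+v\cdot\nabla_yS^a|\leq CA^2/m,\label{res}\\
\|S^a-S^{a'}\|_{W^{1,\infty}_{t,y}}\leq e^{o(P)}|a-a'|^{1/2}.\label{dep}
\end{gather}
\end{lemma}

\begin{proof}
On the graph, $v$ is an integral against $\sgn(\sin z_1)F(z)\,dz$ of derivatives of $G$ evaluated at
$$\big(y_1-z_1,\ e^{-2\sigma}(\gamma(y_1)-\gamma(z_1)-z_2)\big).$$
Since $|z_2|\geq1$, this point stays away from the singularities of $G$ when $\gamma$ is periodic and Lipschitz. So $v$ is smooth near the graph and depends in a Lipschitz way on $\gamma\in L^\infty$. The usual iteration for first order equations gives a unique smooth periodic solution, backward from $t=\tau$, for as long as $\partial_1\gamma$ stays bounded. It is even by uniqueness.

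Let $p=e^{-2\sigma}\partial_1\gamma$. As long as $|p|\leq1$, Lemma \ref{lem:cross} and \eqref{dini} give $|\nabla_X\mathsf u|\leq CA$. Along the characteristics of \eqref{curve},
$$\dot p=-2\dot\sigma p+\partial_1\mathsf u_2+(\partial_2\mathsf u_2-\partial_1\mathsf u_1)p-\partial_2\mathsf u_1\,p^2=-2\dot\sigma p+O(A).$$
Hence $|p(t)|\leq CA\int_t^\tau e^{2(\sigma(s)-\sigma(t))}ds\leq CA/m<1$, and the solution exists on $[0,\tau]$.

Let $D_t=\partial_t+v\cdot\nabla_y$. Lemma \ref{lem:cross} gives $\big|D_t\ln|\sin y_1|\big|\leq CA$. The function $D_t(y_2-\gamma)$ vanishes on the graph, and its derivative in $y_2$ is $\partial_2\mathsf u_2-p\,\partial_2\mathsf u_1=O(A)$. So $\big|D_t\ln|y_2-\gamma|\big|\leq CA$. Since $F$ is a $C/m$-Lipschitz function of these two logarithms, \eqref{res} follows.

We turn to \eqref{dep}. For any graph with $|p|\leq1$, the corresponding vorticity $S$ satisfies
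$$\sup_X\int|\nabla G(X-Z)|\,|\partial_{Z_2}S|\,dZ\leq CAm.$$
Here we used the gradient bound where $|X_1-Z_1|\leq e^{-Cm}$, and the bound on the vertical variation elsewhere. Set $\bar\gamma=\gamma^a-\gamma^{a'}$. Interpolating linearly between the two graphs, we get
$$\|\mathsf u^a-\mathsf u^{a'}\|_{L^\infty}\leq CA|a-a'|+CAm\,e^{-2\sigma}\|\bar\gamma\|_{L^\infty}.$$
Subtracting the two equations \eqref{curve} then yields
$$|\partial_t\bar\gamma+v^a_1(t,y_1,\gamma^a)\,\partial_1\bar\gamma|\leq CAm\|\bar\gamma\|_{L^\infty}+e^{Cm}|a-a'|.$$
Since $Am\tau=o(P)$, we obtain $\|\bar\gamma\|_{L^\infty}\leq e^{o(P)}|a-a'|$.

Next, $\mathsf u$ is harmonic in an $e^{-Cm}$-neighbourhood of the graph, so $|\nabla^2v|\leq e^{Cm}$ on the graph. Differentiating \eqref{curve} twice gives, along characteristics, $|\frac d{dt}\partial_1^2\gamma|\leq CA|\partial_1^2\gamma|+e^{Cm}$. Thus $|\partial_1^2\gamma|\leq e^{Cm}$, and by interpolation $|\partial_1\bar\gamma|\leq e^{o(P)}|a-a'|^{1/2}$. The equation gives the same bound for $\partial_t\bar\gamma$, and \eqref{dep} follows.
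\end{proof}

\emph{Second phase: sliding, $\tau\leq t\leq1$.} Here $\sigma=-m$. Split the pattern into its two halves
$$S_\pm=A\sgn(\sin y_1)F(y)\mathbf 1_{\pm y_2>0},\qquad\Psi_\pm=\Delta_\sigma^{-1}S_\pm.$$
In the variables $X$ they are at distance at least $2e^{2m}$ from each other. So \eqref{dini} holds for each of them when $\rho\leq1$, and Lemma \ref{lem:cross} a) applies. Since also $|v_2|\leq CA\leq CA|y_2|$ on their supports,
\begin{equation}\label{res2}
|\nabla^\perp\Psi_\pm\cdot\nabla S_\pm|\leq CA^2/m.
\end{equation}
In addition $|\Psi_\pm|+|\nabla\Psi_\pm|\leq\exp(-e^m)$ for $\pm y_2\leq0$. In this phase $S_-$ will be translated horizontally by $d(t)$, where $d$ increases from $0$ to $\pi$, is constant near the endpoints, and satisfies $\|d\|_{C^2}\leq C$. The translation by $\pi$ changes $S_-$ into $-S_-$.

\medskip
\emph{Third phase: crosses, $1\leq t\leq2$.} Here $|\sigma|\leq m$ and
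$$S^a=aA\sgn(y_2\sin y_1)F(y).$$
By \eqref{flux} and \eqref{dini},
\begin{equation}\label{flux2}
\big|v\cdot\nabla_y\ln|y_2\sin y_1|\big|\leq CA.
\end{equation}
Where the factor $q_1$ varies, we have $|y_2|\geq e^{3m}$, while $|v_2|\leq CAe^{2m}$. So \eqref{res} holds in this phase as well, and \eqref{dep} is obvious.

\subsection{Localization and proof of Proposition \ref{prop:block}}

Choose a function $\vartheta$ which equals $1$ on $[e^{-5m},\pi-e^{-5m}]$, is supported in $[-e^{-5m},\pi+e^{-5m}]$, and satisfies $\sum_j\vartheta(\cdot-j\pi)=1$ and $\|\vartheta\|_{C^3}\leq e^{Cm}$. In the first and third phases we set
$$\Psi=\chi(y_2/W)\sum_{j\in\mathbb Z}\vartheta(y_1-j\pi)\,\Delta_\sigma^{-1}S^{a_j},\qquad a_j=\chi(j\pi/W).$$
In the second phase we set
$$\Psi=\chi(y_2/W)\big[E_0(y_1)\Psi_+(y)+E_d(y_1)\Psi_-(y_1-d,y_2)\big]+\dot d\,\chi\Big(\frac y{4W}\Big)\Theta(y_2).$$
Here $E_d=\sum_j\chi((j\pi+d)/W)\,\vartheta(\cdot-d-j\pi)$, and $\Theta$ is a fixed smooth function equal to $0$ for $y_2\geq\frac12$ and to $-y_2$ for $y_2\leq-\frac12$. Since $E_\pi=E_0$, the definitions match at $t=\tau$ and at $t=1$.

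For the dormant block we take $\sigma=-m$ on $[1,2]$. For the fired block, $\sigma$ is chosen in the proof of (iv).

\medskip
\emph{Proof of} (i). Call a quantity negligible if it is bounded by $e^{o(P)}W^{-1/2}$. This property survives multiplication by $|\nabla_y\Psi|\leq e^{o(P)}$. The errors caused by $\chi(y_2/W)$ are negligible, because $|\gamma|\leq e^{Cm}$ and $G$ decays exponentially.

Consider the first and third phases. Where $\vartheta(y_1-j\pi)=1$, the right-hand side of \eqref{iny} is $O(A^2/m)$ by \eqref{res}. Where two cut-offs overlap, all the $S^a$ vanish by \eqref{suppF}, and $\Omega$ is the commutator $[\Delta_\sigma,\vartheta(\cdot-j\pi)]$ applied to $\Delta_\sigma^{-1}(S^{a_j}-S^{a_{j-1}})$. By \eqref{dep}, this function and its first derivatives in $(t,y)$ are negligible.

In the second phase the derivatives of $E_0$ and $E_d$, of orders one to three, are negligible. Up to negligible terms,
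$$\Omega=E_0S_++E_dS_-(y_1-d,y_2)+e^{-2m}\dot d\,\chi\Big(\frac y{4W}\Big)\Theta''.$$
With the same accuracy, the velocity in the variables $y$ is $E_0\nabla^\perp\Psi_+$ on the support of the first term, and $E_d\nabla^\perp\Psi_-(y_1-d,y_2)+(\dot d,0)$ on the support of the second. By \eqref{res2}, these two terms contribute $O(A^2/m)$ to $\E(U)$. The last one contributes $O(Ae^{-2m})$. Together with \eqref{outerforce} and $A^2/m\leq\tau$, this proves the bound on $\E(U)$. The pointwise bounds follow from the formulas, since $\nabla_x$ costs at most $e^{6P+5m}$ times $\nabla_y$.

At $t=0$ we have $\dot\sigma=0$ and $\sigma=5m$. Up to a negligible bounded function, $\Omega(0)$ equals $S^{a_j}(0)$ in the strip $j\pi<y_1<(j+1)\pi$. We estimate its oscillation in the variables $X$. A ball of diameter less than $e^{-4m}$ which meets the support lies in a single strip, and \eqref{dini} gives the bound $CA/m$. On the other hand, each vertical line meets the support in a set of length at most $2e^{4m-2\sigma}=2e^{-6m}$. So the mean of the absolute value over any larger ball is at most $CAe^{-2m}$. This completes the proof of (i).

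\medskip
\emph{Proof of} (ii) \emph{and} (iii). For $t\geq1$ and $\max_i|y_i|\leq W/2$ we have $\Psi=\Delta_\sigma^{-1}S^1$. Define
$$G_t=\big\{|y_2\sin y_1|<e^{-mt},\ \max_i|y_i|<e^{-t}W\big\}.$$
The stated inclusions hold, and $\Omega=0$ near $\overline{G_t}$ by \eqref{suppF}. In $B(0,e^{-7P})$ the stream function of $U$ is harmonic and odd in each variable. Moreover $|\nabla U|\leq CAm$ there, by \eqref{strain}, because $F=0$ for $|X|\leq e^{-m}$. Interior estimates give (ii).

If $|w|\leq e^{-8P}$, then $w$ contributes at most $e^{-2P+m}$ to $\dot y$. By \eqref{flux2}, a trajectory of $U+w$ on the part $|y_2\sin y_1|=e^{-mt}$ of $\partial G_t$ satisfies $\frac d{dt}\ln|y_2\sin y_1|\geq-CA-1>-m$. On the rest of $\partial G_t$ we have $|\dot y|\leq e^{Cm}\ll W$. In both cases the trajectory is leaving $G_t$.

Finally, let $y\in\partial G_t$, and put $\epsilon=\ell^{2/3}$ and $y'=((1-\epsilon W^{-3})y_1,(1-\epsilon)y_2)$. The point $y'$ satisfies the inequalities defining $G_t$ with a margin of at least $\epsilon e^{-3P}$. Changing $x$ and $t$ by $\ell$ changes both sides of these inequalities by at most $\ell e^{9P}$, which is much smaller. This proves (iii).

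\medskip
\emph{Proof of} (iv). In polar coordinates, \eqref{strain} gives for $0\leq\sigma\leq m$
$$-\Lambda=\partial_1U_1(t,0)=\dot\sigma+\frac{Am}\pi\int_0^{2\sigma/m}q+O(A).$$
So $\Lambda\geq cAm$ when $\sigma$ rests at $m/2$, and $\Lambda\leq-cAm$ when $\sigma$ rests at $m$. Starting at $t_0$, move $\sigma$ from $-m$ to $m/2$ in time $\tau$, following a fixed smooth profile. Wait until the time $t_1$ at which $\lambda=k$. Then move $\sigma$ to $m$ in time $\tau$, leave it there, and let $t_2$ be the time at which $\lambda$ returns to $1$. Each transition contributes at most $CAm\tau=o(P)$ to $\int|\Lambda|$. Each wait lasts at most $C\ln k/(Am)\leq Cn^{-2}$. \qed

\section{Transmission of a perturbation between two blocks}\label{sec:transfer}

\subsection{Configurations and signals}

Fix a large integer $n_0$. For $n\geq n_0$ let $c_n=(1/n,0)$ and $D_n=B(c_n,e^{-P_n})$. The discs $D_n$ and $D_{n+1}$ are at distance comparable to $n^{-2}$. Since $P_{n+1}/P_n\to1$,
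\begin{equation}\label{ratio}
\ell_{n+1}=\ell_n^{1+o(1)}\leq\ell_n,\qquad\delta_{n+1}=\delta_n\ell_n^{o(1)}.
\end{equation}

A \emph{configuration} of depth $N$ is a field $U$ obtained as follows. For each $n_0\leq n\leq N$ we place at $c_n$ a block of index $n$, dormant or fired, and we add to it at most four \emph{pulses}. The pulses will be given explicitly. Each is smooth, divergence free, supported in $D_n$ and zero for $t\leq1$. Each is bounded in every $C^j_{t,x}$ by a constant depending only on $n$ and $j$, and changes $\E(U)$ by at most $\ell_n$ in $L^1L^\infty$. Thus
\begin{equation}\label{force}
\|\E(U)\|_{L^1([0,2],L^\infty(D_n))}\leq Cn^{-3}.
\end{equation}

Fix a point $x_N$ with $|x_N-c_N|=\frac34e^{-P_N}$. Fix also a smooth divergence-free field $w_N$ which is supported in $B(x_N,4\ell_N)$, equals $(\ell_N^2,0)$ on $B(x_N,2\ell_N)$, and satisfies $|\nabla^jw_N|\leq C_j\ell_N^{2-j}$. To a configuration $U$ we associate the smooth solution $u=U+w$ of the Euler equations on $[1,2]$ with force $\E(U)$ and with $w(1)=w_N$. The difference satisfies
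\begin{equation}\label{eqw}
\partial_tw+\PP\dv(U\otimes w+w\otimes U+w\otimes w)=0.
\end{equation}

The vorticities of $U$ and $u$ have zero mean. By \eqref{force} and Proposition \ref{prop:block} (i), their $L^p$ norms for $p\geq2$ are at most
\begin{equation}\label{Lp}
C+C\sup_nA_ne^{-P_n/p}\leq C(\ln p)^{16},
\end{equation}
and their $L^1$ norms are bounded. So the velocities are uniformly bounded, and the vorticities are supported in a fixed ball. The Calder\'on--Zygmund inequality and \eqref{eqw} give, for $V=U$ and $V=u$,
\begin{equation}\label{apriori}
\|V\|_{H^1\cap C^{1/2}}\leq C,\qquad\|\nabla V\|_{L^p}\leq Cp^2,\qquad\|\partial_tw\|_{L^2}\leq C.
\end{equation}
The constants are independent of $n_0$, of $N$ and of the configuration.

\begin{definition}
A configuration has a \emph{signal of level $n$ ending at time $s$} if there are an interval $I=[s_0,s]\subset[1,2]$ of length at most $\ell_n^{20}$ and a ball $B(x_0,\ell_n)\subset D_n\setminus B(c_n,\ell_n)$ such that
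$$\curl w=0\ \text{ on }I\times B(x_0,\ell_n),\qquad\Big|\int_Iw(t,x_0)\,dt\Big|\geq\delta_n.$$
\end{definition}

\subsection{The transmission estimate}

Fix a nonzero function $\beta\in C_c^\infty(0,1)$ with $0\leq\beta\leq1$. Fix a smooth radial probability density $\phi$ supported in $\{2<|x|<3\}$, and let $\phi_n=\ell_n^{-2}\phi((\cdot-c_n)/\ell_n)$. Set $\theta_n=\ell_{n+1}^{20}$.

A signal in $D_{n+1}$ may be screened by the vorticity around it, and so be invisible from $D_n$. The next result shows that two pulses make it visible, at the cost of a fixed power of $\ell_n$.

\begin{proposition}\label{prop:transfer}
Let $n_0\leq n<N$. Consider a configuration which has a signal of level $n+1$ ending at a time $s\leq3/2$. Assume that it has at most two pulses in $D_{n+1}$, both supported in $B(c_{n+1},\ell_{n+1})$. Set $t_0=s+\theta_n$. By adding at most two pulses in $D_{n+1}$, one obtains a configuration such that
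\begin{equation}\label{input}
\Big|\iint\beta\Big(\frac{t-t_0}{\theta_n}\Big)\phi_n(x)\,w_2(t,x)\,dx\,dt\Big|\geq\delta_n\ell_n^{57}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof $\ell=\ell_{n+1}$, $\delta=\delta_{n+1}$, $\theta=\ell^{20}$ and $\rho=\ell^3$.

\medskip
\emph{Step 1: the pulses.} Let $\mathcal M(x)=\sup_{t\in I}|\int_{s_0}^tw(t',x)\,dt'|$. Then $\mathcal M\leq C\theta$ and $\mathcal M(x_0)\geq\delta$. Starting from $x_0$, move by at most $\ell^2$ to a point where $\mathcal M$ is more than twice as large, and repeat for as long as possible. There are at most $\log_2(1/\delta)\ll1/\ell$ moves. We reach a point $x_*\in B(x_0,\ell/2)$ such that
$$\delta\leq M:=\mathcal M(x_*)\leq C\theta,\qquad\mathcal M\leq2M\ \text{ on }B(x_*,\ell^2).$$
Choose $s'\in I$ and a unit vector $\mathbf e$ such that $\int_{s_0}^{s'}w(t,x_*)\,dt=M\mathbf e$. Note that $s'-s_0\geq c\delta$. Let $\beta_*$ be a smooth function supported in $[s_0,s']$ which increases to $1$ in time $\delta^2$, stays equal to $1$, and decreases to $0$ in time $\delta^2$. The field $Z(t)=\int_{s_0}^t\beta_*w\,dt'$ is harmonic and bounded by $3M$ on $B(x_*,\ell^2)$. Hence, on $B(x_*,2\rho)$,
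\begin{equation}\label{Z}
|\nabla^jZ|\leq C_jM\ell^{-2j},\qquad Z(t)=M\mathbf e+O(M\ell)\quad\text{for }t\geq s.
\end{equation}

Let $\Xi=\PP(0,\phi_n)$, so that $\int\phi_nw_2=\int w\cdot\Xi$ and $|\nabla\Xi|\leq C\ell^{-3}$. Outside $D_n$ we have $\Xi=-\frac1{2\pi}\nabla\partial_2\ln|x-c_n|$. Thus $H=\nabla\Xi(x_*)$ is symmetric and trace free, $|H|\geq c$, and $\nabla\Xi=H+O(\ell|H|)$ on $B(x_*,2\rho)$. Set
$$\varphi=|H|^{-1}H:\nabla^2(\mathbf e\cdot\nabla\chi).$$
A nonzero differential operator with constant coefficients cannot annihilate $\chi$. By compactness, $\|\varphi\|_{L^2}\geq c$. The two pulses are
\begin{gather*}
V_1=\beta_*(t)\bar V,\qquad\bar V=\rho^3\nabla^\perp\Big[\chi\Big(\frac{x-x_*}\rho\Big)\Big],\\
V_2=\beta\Big(\frac{t-s}\theta\Big)\rho^3\nabla^\perp\Big[\varphi\Big(\frac{x-x_*}\rho\Big)\Big].
\end{gather*}
Adding a field $V$ with vorticity $\mu$ changes $\E(U)$ by
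\begin{equation}\label{change}
\partial_t\mu+(U+V)\cdot\nabla\mu+V\cdot\nabla\Omega.
\end{equation}
Here $|\nabla^jV|\leq C\rho^{2-j}$, and $|\nabla\Omega|\leq1/\ell$ on the support of $V$. So \eqref{change} is $O(\rho+\theta)$ in $L^1L^\infty$, as required. For $i,j\in\{0,1\}$ we denote by $u^{ij}$ and $w^{ij}$ the fields associated with the configuration $U+iV_1+jV_2$.

\medskip
\emph{Step 2: response to the first pulse.} We work on $[s_0,s+2\theta]$. Let $z^j=w^{1j}-w^{0j}$ and $b=u^{0j}+V_1$. On the time support of $V_1$ we have $w^{0j}=w$. So \eqref{eqw} gives
$$\partial_tz^j+\PP\dv(b\otimes z^j+z^j\otimes b+z^j\otimes z^j)=\partial_t\bar z,\qquad\bar z=-\PP(Z\cdot\nabla\bar V+\bar V\cdot\nabla Z).$$
By \eqref{Z}, $\|\bar z\|_{H^2}\leq CM$, and
\begin{equation}\label{zbar}
\|\bar z+M\,\mathbf e\cdot\nabla\bar V\|_{L^2}\leq CM\rho^2\ell\qquad\text{for }t\geq s.
\end{equation}
The error $R=z^j-\bar z$ vanishes at time $s_0$, is bounded, and solves
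$$\partial_tR+\PP\big[(b+z^j)\cdot\nabla R+R\cdot\nabla(b+\bar z)\big]=-\PP\big[b\cdot\nabla\bar z+\bar z\cdot\nabla b+\bar z\cdot\nabla\bar z\big].$$
By \eqref{apriori} and H\"older's inequality, $\frac d{dt}\|R\|_{L^2}\leq Cp^2\|R\|_{L^2}^{1-2/p}+CM$. Take $p=\ln(1/(\theta\delta))$, so that $p^2\theta\leq1$. Gronwall's lemma applied to $\|R\|_{L^2}+\theta M$ gives
\begin{equation}\label{zerr}
\|z^j-\bar z\|_{L^2}\leq C\theta M.
\end{equation}

\medskip
\emph{Step 3: response to both pulses.} Let $Q^j(t)=\int z^j\cdot\Xi$. Then $Q^0(s)=Q^1(s)$, and for $t\geq s$
$$\dot Q^j=\int(u^{0j}\otimes z^j+z^j\otimes u^{0j}+z^j\otimes z^j):\nabla\Xi.$$
By \eqref{apriori}, the field $u^{01}-u^{00}-V_2=w^{01}-w^{00}$ is $O(\theta)$ in $L^2$. With \eqref{zerr} and $M\leq C\theta$, we get
$$\dot Q^1-\dot Q^0=\int(V_2\otimes\bar z+\bar z\otimes V_2):\nabla\Xi+O(\ell^{-3}\theta M).$$
Since $H$ is symmetric and trace free, $\int\nabla^\perp f_1\cdot H\nabla^\perp f_2=\int f_1\,H:\nabla^2f_2$ for test functions $f_1,f_2$. So \eqref{zbar} yields
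$$\dot Q^1-\dot Q^0=-2M\ell^{15}|H|\,\beta\Big(\frac{t-s}\theta\Big)\big(\|\varphi\|_{L^2}^2+O(\ell)\big)+O(M\ell^{17}).$$
Consequently, for $t\in[t_0,t_0+\theta]$,
$$\int\phi_n\,(w_2^{10}-w_2^{00}-w_2^{11}+w_2^{01})\,dx=Q^0-Q^1\geq c\,\delta\ell^{35}.$$
Integrate this against $\beta((t-t_0)/\theta)$. For one of the four configurations, the left-hand side of \eqref{input} is at least $c\,\delta\ell^{55}$. We conclude by \eqref{ratio}.
\end{proof}

\section{Amplification of a perturbation inside a block}\label{sec:ampli}

The next result recovers more than what was lost in the transmission.

\begin{proposition}\label{prop:ampli}
Let $n_0\leq n<N$ and $t_0\in[1,3/2]$. There are two pulses, depending only on $n$ and $t_0$, supported in $B(c_n,\ell_n/2)$ and zero for $t\leq t_0$, with the following property. Suppose that a configuration consists in $D_n$ of the block fired at $t_0$ and of these two pulses, and that it satisfies \eqref{input}. Then it has a signal of level $n$ ending before $t_0+Cn^{-2}$.
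\end{proposition}

In this section we take $c_n$ as the origin and drop the index $n$. The letter $U$ denotes the fired block alone, $V$ the sum of the two pulses, and $\mu=\curl V$. We have $\ell^{21}\leq\theta\leq\ell^{20}$. We set
$$\kappa=\ell^{90},\qquad J_i=[t_i,t_i+\theta],\qquad\beta_i(t)=\beta((t-t_i)/\theta).$$
By Proposition \ref{prop:block}, $e^{-P}\leq\lambda\leq ke^P$ on $[t_0,t_2+\theta]$. Moreover $\lambda\simeq1$ on $J_0\cup J_2$, and $\lambda\simeq k$ on $J_1$.

\subsection{Lagrangian coordinates and the two pulses}

Define $\xi$ by
$$x_1=\frac r\lambda\,\xi_1,\qquad x_2=\frac{r\lambda}k\,\xi_2.$$
The region $|\xi|\leq10$ lies in $B(0,\ell/2)$. It is flat on $J_0$, tall on $J_1$, and flat again on $J_2$. In it, the trajectories of $U$ solve $\dot\xi_i=\xi_ib_i$, and this vector field is $O(\kappa)$ in $C^{15}_\xi$. Let $\eta(t,x)$ be the value of $\xi$ at time $t_1$ on the trajectory through $(t,x)$. Then $dx=(r^2/k)\,d\eta$, and on $|\eta|\leq5$
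\begin{equation}\label{labels}
\eta=\xi+O(\kappa),\qquad\text{and}\qquad k\,\partial_{\xi_1}\eta_2=O(\kappa)\quad\text{on }J_1.
\end{equation}
These bounds hold in $C^{12}_\xi$, and also after one time derivative. The second one holds because $\partial_{\xi_1}(\xi_2b_2)=O(r/(k\ell))$ on $J_1$, together with its derivatives.

A \emph{wave} is a function $f_1(\eta)\cos(k\eta_2)+f_2(\eta)\sin(k\eta_2)$, with $f_1,f_2$ supported in $|\eta|\leq2$. Its \emph{size} is $\|f_1\|_{C^2}+\|f_2\|_{C^2}$. If a wave $f$ has size at most $1$ and zero integral, then
\begin{equation}\label{wave}
\|K*f\|_{L^2}\leq C\,\frac{r\lambda}{k^2}\cdot\frac r{\sqrt k}\qquad\text{on }J_0\cup J_1.
\end{equation}
Indeed, $\partial_{x_2}(k\eta_2)\simeq k^2/(r\lambda)$. Two integrations by parts give $f=\partial_{x_2}f'+f''$ with $|f'|\leq Cr\lambda/k^2$ and $|f''|\leq C/k^2$. Both functions are supported in a set of area $Cr^2/k$ and diameter $Cr$. As $f''$ has zero integral, $\|K*f''\|_{L^2}\leq Cr\|f''\|_{L^2}$ by Poincar\'e's inequality.

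The pulses are $\nabla^\perp\varphi_0$ and $\nabla^\perp\varphi_1$, where all derivatives are taken in $x$ and
\begin{gather*}
\varphi_0=\beta_0\,\frac{r^3\lambda^3}{k^4}\,\chi(\eta)\sin(k\eta_2),\\
\varphi_1=\Delta\partial_1\partial_2\Phi,\qquad\Phi=\beta_1\,\frac{r^7}{k^6}\,\chi(\eta)\cos(k\eta_2).
\end{gather*}
By \eqref{labels}, a derivative in $x$ costs a factor $Ck^2/r$ on $J_0$ and a factor $Ck/r$ on $J_1$. Therefore
\begin{equation}\label{V}
|V|\leq Cr^2\lambda/k^2,\qquad|\nabla V|\leq Cr,\qquad|V|\,|\nabla\mu|\leq Cr^2.
\end{equation}
Keeping the leading terms, we find
\begin{align}
\nabla\mu&=-\beta_0k^2\big[(0,\chi(\eta)\cos(k\eta_2))+O(\kappa)\big]&&\text{on }J_0,\label{mu0}\\
\nabla\mu&=O(k)&&\text{on }J_1,\label{mu1}\\
\partial_1^2\partial_2^2\Phi&=-\beta_1r^3k^{-2}\big[(\partial_1^2\chi)(\eta)\cos(k\eta_2)+O(\kappa)\big]&&\text{on }J_1.\label{Phi}
\end{align}
Each $O(\cdot)$ stands for a wave of that size, whose coefficients at fixed $\eta$ have total variation in time of the same order. In the same sense $\mu=O(r)$. Now $\partial_t+U\cdot\nabla$ is the time derivative at fixed $\eta$, and the block has no vorticity here. So \eqref{change} is $O(r)$ in $L^1L^\infty$, and these fields are admissible pulses.

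\subsection{Proof of Proposition \ref{prop:ampli}}

Assume for contradiction that no signal of level $n$ ends at or before $t_2+\theta$. Let $\mathcal Q_t=\{|\eta|\leq3\}$ for $t\geq t_0$, and $\mathcal Q_t=\emptyset$ for $t<t_0$. Recall that $w(1)=0$ in $D_n$. Let $T^*\leq t_2+\theta$ be the largest time such that
\begin{equation}\label{boot}
\curl w(t)=0\quad\text{in }G_t\setminus\mathcal Q_t,\qquad1\leq t\leq T^*.
\end{equation}
In Steps 1 and 2 we work on $[1,T^*]$.

\medskip
\emph{Step 1: the harmonic part.} Let $x'$ be a point such that $B(x',\ell)\subset G_s\setminus B(0,\ell)$ for $|s-t|\leq\ell$. By the mean value property and \eqref{apriori}, $|\partial_tw(s,x')|\leq C/\ell$ for such $s\leq t$. Since there is no signal on $[t-\delta^{1/2},t]$,
\begin{equation}\label{inst}
|w(t,x')|\leq C\delta^{1/2}/\ell.
\end{equation}
(If $t<1+\delta^{1/2}$, we use $w(1,x')=0$ instead.) Proposition \ref{prop:block} (iii) and the H\"older bound in \eqref{apriori} now give
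\begin{equation}\label{moat}
|w|\leq C\ell^{1/4}\leq\tfrac12e^{-8P}\qquad\text{on }\partial G_t.
\end{equation}
So no trajectory of $u$ enters $G_t$.

Let $\zeta=\mathbf 1_{G_t}\curl w$, $v=K*\zeta$ and $h=w-v$. The function $\zeta$ is smooth, vanishes for $t\leq t_0$, and solves
\begin{equation}\label{zeta}
\partial_t\zeta+(U+V+h+v)\cdot\nabla\zeta=-(h+v)\cdot\nabla\mu.
\end{equation}
In particular $\int\zeta=0$. Also $|\zeta|\leq1$, because the vorticity $\mu+\zeta$ of $u$ in $G_t$ is created only by the force of the pulses.

With $z=x_1+ix_2$, the function $h_1-ih_2$ is holomorphic in $G_t$. The function $v_1-iv_2$ is holomorphic for $|z|>\ell/2$ and vanishes at infinity. Hence $\int\phi_nw\,dx=h(t,0)$, and
$$h_1-ih_2=\sum_{j\geq0}h^{(j)}(t)z^j,\qquad h^{(j)}=\frac1{2\pi i}\oint_{|z|=2\ell}\frac{w_1-iw_2}{z^{j+1}}\,dz.$$
By \eqref{inst}, $\|h\|_{C^1(B(0,\ell))}\leq k^{-49}$. Since there is no signal, we also have $|\int_Ih^{(j)}dt|\leq\delta(2\ell)^{-j}$ whenever $|I|\leq\theta$.

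For a function $B$ of time, write $\|B\|_{BV}=\sup|B|+\int|\dot B|$. On $J_0$ and on $J_1$, the trajectory $x(t,\eta)$ and its derivatives in $\eta$ have $BV$ norm $O(r)$. Integrating by parts in time in each term of the series, we obtain for subintervals $I$ of $J_0$ or $J_1$
\begin{equation}\label{ibp}
\begin{gathered}
\Big|\int_IB\,h(t,0)\,dt\Big|\leq C\delta\|B\|_{BV},\\
\Big\|\int_IB\,\big[h(t,x(t,\eta))-h(t,0)\big]dt\Big\|_{C^2_\eta}\leq C\kappa\delta\|B\|_{BV}.
\end{gathered}
\end{equation}

\medskip
\emph{Step 2: the recorded wave.} Let $\tilde\zeta$ solve
$$(\partial_t+U\cdot\nabla)\tilde\zeta=-h\cdot\nabla\mu,\qquad\tilde\zeta(t_0)=0,$$
and let $\tilde v=K*\tilde\zeta$. By \eqref{mu0}, \eqref{mu1} and \eqref{ibp}, $\tilde\zeta$ is a wave of size $O(\delta k^2)$ with zero integral. On $J_1$,
\begin{equation}\label{record}
\tilde\zeta=\delta k^2\big[\varsigma\,\chi(\eta)\cos(k\eta_2)+O(\kappa)\big],\qquad\varsigma=\frac1\delta\int\beta_0\,h_2(t,0)\,dt.
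\end{equation}
Assumption \eqref{input} says that $|\varsigma|\geq\ell^{57}$, and $|\varsigma|\leq C$ by \eqref{ibp}.

Set $\mathcal N=\delta r^2k^{1/2}$. By \eqref{wave}, $\|\tilde v\|_{L^2}\leq C\mathcal N\lambda/k$ on $J_0\cup J_1$. At all times we have the crude bounds $|\nabla_x\eta|\leq k^2$ and $\|\tilde v\|_{L^2\cap W^{1,\infty}}\leq\delta k^5$.

The difference $\zeta'=\zeta-\tilde\zeta$, with velocity $v'=v-\tilde v$, solves
$$\partial_t\zeta'+(U+V+h+\tilde v)\cdot\nabla\zeta'+v'\cdot\nabla(\zeta+\mu)=-\dv\mathcal F,$$
where $\mathcal F=V\tilde\zeta+\tilde v\mu+(h+\tilde v)\tilde\zeta$. By \eqref{V} and the bounds above,
$$\|\mathcal F\|_{L^2}\leq Cr\mathcal N\big(k^{-1}\mathbf 1_{J_0}+\mathbf 1_{J_1}\big)+\delta k^{-40}.$$
We keep the linear part of $U$, and we cut off the stream function of the rest of $U+h$ between the radii $\ell/2$ and $\ell$. This does not affect the equation, and the transport field then has gradient at most $|\Lambda|+C$ on the whole plane. By Lemma \ref{lem:energy} and Proposition \ref{prop:block} (iv), errors grow by a factor at most $Cke^P$ on each of $[t_0,t_1]$ and $[t_1,t_2]$, and by a bounded factor on each $J_i$. Since $re^P\leq\kappa$, we conclude that
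\begin{equation}\label{vprime}
\|v'\|_{L^2}\leq C\kappa\,\mathcal N\lambda/k\quad\text{on }J_0\cup J_1,\qquad\|v\|_{L^2}\leq2\delta k^5\quad\text{at all times}.
\end{equation}

\medskip
\emph{Step 3: $T^*=t_2+\theta$.} We have $\|v\|_{L^\infty}\leq C\|v\|_{L^2}^{1/2}\|\zeta\|_{L^\infty}^{1/2}\leq k^{-47}$. By \eqref{V}, along a trajectory of $u$ in $\mathcal Q_t$,
$$|\dot\eta|=|(V+h+v)\cdot\nabla\eta|\leq Cr.$$
Inside $G_t$, the function $\curl w$ can be nonzero only on trajectories which have met the support of $\mu$. These stay in $|\eta|\leq5/2$ up to time $T^*$. Together with \eqref{moat} and continuity, this shows that \eqref{boot} extends beyond $T^*$ if $T^*<t_2+\theta$. Hence $T^*=t_2+\theta$.

\medskip
\emph{Step 4: the echo.} Fix $t'\in J_2$. Let $\Pi$ be the function transported by $U$ which equals $x_1^2-x_2^2$ at time $t'$, cut off between $|\eta|=3$ and $|\eta|=4$. With $c'=\lambda(t')^{-2}\simeq1$, we have
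$$\Pi=c'r^2\big(\eta_1^2+O(\kappa)\big)\qquad\text{in }C^2(|\eta|\leq3).$$
Hence $\|\Pi\|_{C^2_x}\leq k^4$ at all times. On $J_0\cup J_1$ we have $|\nabla\Pi|\leq Crk$ and $|\nabla^2\Pi|\leq Ck^2$. On $J_1$ and in $\mathcal Q_t$ we have, more precisely, $\nabla^2\Pi=c'\lambda^2(\nabla^2x_1^2+O(\kappa))$. Equation \eqref{zeta} gives
$$\frac d{dt}\int\zeta\,\Pi=\int(\zeta V+\mu v)\cdot\nabla\Pi+\int\mu\,h\cdot\nabla\Pi+\int\zeta(h+v)\cdot\nabla\Pi=:I_1+I_2+I_3.$$
We will use the identity $\int(\curl v)\,v\cdot\nabla\Pi=-\int v\otimes v:\nabla\nabla^\perp\Pi$ and its polarized form.

Writing $\zeta=\curl v$ and integrating by parts, we get
$$|I_3|\leq Ck^4\|v\|_{L^2}\big(\|v\|_{L^2}+\|h\|_{C^1(B(0,\ell))}\big)\leq C\delta k^{-40}.$$
In the variables $\eta$, the function $\mu\nabla\Pi$ has $BV$ norm $O(r^2k)$ in time. So \eqref{ibp} gives $|\int I_2\,dt|\leq C\delta r^4$. Finally,
$$I_1=-\int(V\otimes v+v\otimes V):\nabla\nabla^\perp\Pi,$$
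and $\|V\|_{L^2}\leq C\beta_ir^3\lambda k^{-5/2}$ on $J_i$ for $i=0,1$. On $J_0$ this gives $|I_1|\leq C\delta r^5/k$.

On $J_1$ we replace $v$ by $\tilde v=\nabla^\perp\tilde\psi$, using \eqref{vprime}, and we replace $\Pi$ by $c'\lambda^2x_1^2$. We obtain
$$I_1=-4c'\lambda^2\int\varphi_1\,\partial_1\partial_2\tilde\psi\,dx+O(\kappa\beta_1\delta r^5k).$$
By the choice of $\varphi_1$, the integral equals $\int\tilde\zeta\,\partial_1^2\partial_2^2\Phi\,dx$. So \eqref{Phi} and \eqref{record} yield
$$I_1=-2c'\,\frac{\lambda^2}{k^2}\,\beta_1\,\delta r^5k\,\big(\varsigma\|\partial_1\chi\|_{L^2}^2+O(\kappa)\big).$$
Since $|\varsigma|\geq\ell^{57}\gg\kappa$, we conclude that for every $t'\in J_2$
\begin{equation}\label{echo}
-\sgn(\varsigma)\int\zeta(t',x)\,(x_1^2-x_2^2)\,dx\geq c\,\theta\ell^{57}\delta r^5k-C\delta r^4\geq\delta r^6k=\frac\delta r.
\end{equation}

On the other hand, $\int z^2\zeta\,dx=\oint_{|z|=2\ell}z^2(w_1-iw_2)\,dz$ by the residue theorem. We integrate this over $J_2$. Since there is no signal, the result is at most $C\ell^3\delta$ in modulus. By \eqref{echo} it is at least $\theta\delta/r\geq\delta$. This contradiction proves the proposition. \qed

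\section{Non-uniqueness and the inviscid limit, Theorems \ref{main} and \ref{threshold}}\label{sec:proof}

\subsection{The cascade}

\begin{proposition}\label{prop:cascade}
If $n_0$ is large, then for every $N>n_0$ some configuration of depth $N$ has a signal of level $n_0$.
\end{proposition}

\begin{proof}
We prove by downward induction on $n$ that there is a configuration with the following three properties.
\begin{itemize}
\item It has a signal of level $n$ ending before $1+C\sum_{j\geq n}j^{-2}$, which is less than $5/4$.
\item The blocks of index less than $n$ are dormant and carry no pulse.
\item There are at most two pulses in $D_n$, both supported in $B(c_n,\ell_n)$.
\end{itemize}

For $n=N$, take all the blocks dormant and no pulse. Since the velocity is bounded, $\curl w=0$ on $B(x_N,\ell_N)$ for $1\leq t\leq1+\ell_N^{20}$. During this time $|\partial_tw(t,x_N)|\leq C/\ell_N$. So the integral of $w(t,x_N)$ over this interval has modulus at least $\ell_N^{22}/2\geq\delta_N$.

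Assume the claim at level $n+1$, with a signal ending at time $s$. Fire the block of index $n$ at $t_0=s+\theta_n$, and add the two pulses of Proposition \ref{prop:ampli}. This changes nothing before time $t_0$, so the signal of level $n+1$ is still present. Now apply Proposition \ref{prop:transfer}. It modifies the configuration only in $D_{n+1}$, and it gives \eqref{input}. Proposition \ref{prop:ampli} then provides a signal of level $n$ ending before $s+Cn^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By the scaling $\omega\mapsto a\,\omega(at,x)$, $g\mapsto a^2g(at,x)$, we may assume that $T=2$. Let $U^N$ be the configuration given by Proposition \ref{prop:cascade}, let $u^N=U^N+w^N$ be the associated solution, and let $g^N=\E(U^N)$. Extend $w^N$ to $[0,1]$ by $w^N=tw_N$. On this interval $U^N$ and $w_N$ have disjoint supports. So $U^N$ and $u^N$ solve the Euler equations on $[0,2]$ with the same initial vorticity $\omega_0^N$, and with forces $g^N$ and $\tilde g^N$ such that
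\begin{equation}\label{close}
\|g^N-\tilde g^N\|_{L^1L^\infty}\leq C\ell_N.
\end{equation}
The signal of level $n_0$ gives
\begin{equation}\label{far}
\sup_{[1,2]\times D_{n_0}}|u^N-U^N|\geq\delta_{n_0}.
\end{equation}

We have $\omega_0^N=\sum_{n=n_0}^N\Omega_n$, where $\Omega_n$ is the initial vorticity of the block placed at $c_n$ and does not depend on $N$. Let $\omega_0$ be the sum of the whole series. By Proposition \ref{prop:block} (i),
$$\osc(\Omega_n,\rho)\leq C\min\big(n^{14}/P_n,\ e^{7P_n}\rho\big).$$
Hence $\|\Omega_n\|_{\LMO}\leq Cn^{14}P_n^{\alpha-1}$. For $\alpha<1$ the series therefore converges in $\LMO$, and the norms of its partial sums are uniformly small when $n_0$ is large.

To obtain \eqref{modulus}, let $n_1\geq n_0$ be the first index such that $14P_{n_1}\geq|\ln\rho|$. The terms $n<n_1$ contribute $O(\rho^{1/2})$ to $\osc(\omega_0,\rho)$. The others contribute at most $Cn_1^{29/2}/P_{n_1}\leq C(\ln P_{n_1})^{29}/P_{n_1}$. This proves \eqref{modulus}.

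For fixed $n$, the restrictions of $U^N$ to $D_n$ do not depend on $N\geq n$ for $t\leq1$, and they are bounded in every $C^j$ for $t\geq1$. By a diagonal argument, \eqref{force} and \eqref{apriori}, along a subsequence $U^N\to U$ uniformly and $g^N\to g$ in $L^1([0,2],C^0)$. The limit $g$ has zero mean, is smooth in $x\neq0$, and satisfies $\|g\|_{L^1L^\infty}\leq Cn_0^{-2}$. By \eqref{close}, $\tilde g^N\to g$ as well.

By \eqref{apriori}, the fields $w^N$ are bounded and equicontinuous in $(t,x)$. So we may assume that $u^N\to u$ locally uniformly. By \eqref{Lp}, the vorticities converge weakly-$*$ in $L^\infty L^p$ for all $1<p<\infty$, and their supports stay in a fixed ball. We can thus pass to the limit in the weak formulation and in the Biot--Savart law. Both $\curl U$ and $\curl u$ are solutions of $(E)$ with data $(\omega_0,g)$, and they are distinct by \eqref{far}. \qed

\subsection{Proof of Theorem \ref{threshold}}

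Let $\alpha\geq1$. We recall the classical argument. By Lemma \ref{lem:Lp} and the transport estimate, every solution of $(E)$ or $(NS_\varepsilon)$ satisfies $\|\omega(t)\|_{L^p}\leq C\ln p$ for $p\geq2$. Its velocity is therefore bounded, and $\|\nabla u\|_{L^p}\leq Cp\ln p$. The function $e(t)=\|u^\varepsilon-u\|_{L^2}^2$ satisfies
$$\dot e\leq C\varepsilon+Cp\ln p\;e^{1-1/p},\qquad e(0)=0.$$
The same inequality holds with $\varepsilon=0$ for the difference of two solutions of $(E)$. While $e$ is small we choose $p=|\ln e|$. Since $\int_0\frac{de}{e|\ln e|\ln|\ln e|}=\infty$, Osgood's lemma gives b). It also gives $\sup_te(t)\to0$ as $\varepsilon\to0$, uniformly on $\mathcal B_\alpha$.

Now let $\alpha<1$. Theorem \ref{main} shows that b) fails. For $n_0$ large, the pairs $(\omega_0^N,g^N)$ and $(\omega_0^N,\tilde g^N)$, rescaled to $[0,T]$, belong to $\mathcal B_\alpha$. By \eqref{far} and the H\"older bound in \eqref{apriori}, there is $c_0>0$ such that
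$$\|u^N-U^N\|_{L^\infty L^2}\geq c_0\qquad\text{for all }N.$$
Fix any $\varepsilon>0$. By \eqref{close}, $K*(g^N-\tilde g^N)\to0$ in $L^1L^2$. The $L^2$ stability estimate for the 2D Navier--Stokes equations shows that, for $N$ large, the viscous velocities corresponding to these two pairs are within $c_0/3$ of each other in $L^\infty L^2$. One of them is then at distance at least $c_0/3$ from its inviscid counterpart. Hence
$$\sup_{\mathcal B_\alpha}\|u^\varepsilon-u\|_{L^\infty([0,T],L^2)}\geq c_0/3\qquad\text{for every }\varepsilon>0,$$
and c) fails. \qed

\end{document}
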